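\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defe}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bC}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\bGm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fI}{\mathfrak i}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\GM}{\mathrm{GM}}
\newcommand{\p}{\partial}

\begin{document}
\title{Polynomial models for Airy connections and\\ exponential sums with exceptional monodromy}
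\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Katz found a one-variable family of exponential sums with monodromy group $G_2$. We give families with monodromy groups $F_4$, $E_6$, $E_7$ and $E_8$ in all large characteristics. Their phases are explicit polynomials in two, two, three and four variables, and the corresponding oscillatory integrals have the same groups as differential Galois groups. These results come from a uniform theorem: in a minuscule representation, or in the adjoint representation of a simply laced group, every Airy $G$-connection is the twisted Gauss--Manin connection of a polynomial in few variables. As an application, we show that $F_4$ is the differential Galois group of a connection of rank $26$ which is rigid as a $\mathrm{GL}_{26}$-connection.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
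Let $f$ and $y$ be functions on a smooth affine variety $X$ of dimension $m$. The phase $f+ty$ defines two objects on the $t$-line. Over $\bC$, the integrals $\int e^{f+ty}$ are governed by the \emph{twisted Gauss--Manin connection}
\[
\GM(X,f):=H^m\big(\Omega^\bullet(X)[t],\ d+d(f+ty)\wedge\big),
\]
on which $\p_t$ acts by $\p/\p t+y$. Over a finite field of characteristic $p$ with a nontrivial additive character $\psi$, the sums $\sum_{X(\mathbb F_q)}\psi(f+ty)$ are governed by the $\ell$-adic sheaf
\[
\cF(X,f):=R^m\mathrm{pr}_!\,\cL_\psi(f+ty),\qquad \mathrm{pr}:X\times\bA^1\to\bA^1.
\]
The differential Galois group of the first object controls the algebraic relations among the integrals. The geometric monodromy group of the second controls the distribution of the sums. For elementary choices of $f$, these groups are usually classical or finite. Katz discovered an exception.

\begin{thm}[{\cite[Theorem 9.1.1]{Katz90}}]\label{t:Katz}
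Let $\chi_2$ be the quadratic character. For all large $p$, the local system attached to the sums $\sum_y\chi_2(y)\psi(y^7+ty)$ has geometric monodromy group $G_2$.
\end{thm}

The remaining exceptional groups were later reached by constructions which take the group as input. Frenkel and Gross \cite{FG} defined a rigid $G$-connection for every simple group $G$, and Heinloth, Ng\^o and Yun \cite{HNY} obtained its $\ell$-adic counterpart from the geometric Langlands correspondence. For the smallest representations of $E_6$, $E_7$ and $E_8$, their trace functions are sums over Schubert varieties of dimensions $16$, $27$ and $58$. Airy connections and Airy sheaves for $G$ were introduced in \cite{KS21,JKY}, and Kamgarpour and Sage \cite{KS} determined the differential Galois groups of the former.

Our goal is an analogue of Theorem \ref{t:Katz} for every exceptional group. We obtain it by showing that Airy connections come from polynomials.

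\subsection{Polynomial models for Airy connections}
Let $G$ be a simply connected simple complex group of rank $r$, with Lie algebra $\fg$ and fundamental degrees $d_1\le\dots\le d_r=h$. Let
\[
\Lambda=N+w_1p_1+\dots+w_rp_r
\]
be the general element of the Kostant slice (\S\ref{ss:notation}), and give $w_i$ degree $d_i$. Write $w'=(w_1,\dots,w_{r-1})$ and $t=w_r$. For $w'\in\bC^{r-1}$, the \emph{Airy connection} is the $G$-connection
\[
\Ai(w'):=d+\Lambda\,dt
\]
on $\bA^1$. Up to a constant gauge transformation and a change of coordinate, these are the Airy connections of \cite{KS}. For a representation $V$, we write $\Ai_V(w')$ for the module $V[t]$ with the operator $\p_t+\Lambda$.

\begin{thm}\label{t:LG}
\begin{enumerate}
\item[(i)] Let $V$ be a minuscule representation with highest weight $\mu$. There is a weighted homogeneous polynomial $\Phi(x,y;w')$ of degree $h+1$, with $\deg y=1$, such that
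\[
\Ai_V(w')\simeq\GM\big(\bA^c,\Phi(\,\cdot\,;w')\big)\qquad\text{for every }w'.
\]
The Jacobian algebra of $\Phi(\,\cdot\,;0)$ is $H^*(G/P_\mu,\bC)$, and the $c$ variables $(x,y)$ are a minimal system of generators for it.
\item[(ii)] Let $G$ be simply laced. There is a weighted homogeneous polynomial $F(x;y,w')$ of degree $h$, with $\deg y=1$, such that $\Ai_\fg(w')$ is, for every $w'$, the twisted Gauss--Manin connection of
\[
y^{(c-1)/2}\,e^{y(F+t)}\qquad\text{on }\bA^c\times\bGm .
\]
Here $F(x;0,0)$ is the simple singularity of the same type as $G$, written in the minimal number $c\le2$ of variables.
\end{enumerate}
\end{thm}

The factor $y^{(c-1)/2}$ means that $\frac{c-1}{2}\frac{dy}{y}$ is added to the differential. Every simple group other than $G_2$, $F_4$ and $E_8$ has a minuscule representation, and Airy connections for $G_2$ and $F_4$ are special Airy connections for $D_4$ and $E_6$. Thus the theorem describes every Airy connection in some faithful representation of $\fg$.

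\subsection{Main result}
The polynomials can be computed from the cohomology rings of flag varieties. Put
\begin{align*}
Q:={}&x^3+x\,(10y^2z^3-15y^8z^2-15y^{14}z-3y^{20})\\
&+z^5-30y^6z^4+5y^{12}z^3+30y^{18}z^2+14y^{24}z+\tfrac{235}{124}\,y^{30}.
\end{align*}

\begin{thm}\label{t:main}
Let $(K,X,f,n)$ be a row of Table \ref{ta:main}, and embed $K$ in $\mathrm{GL}_n$ by an irreducible representation of dimension $n$.
\begin{enumerate}
\item[(i)] The connection $\GM(X,f)$ on $\bA^1$ has rank $n$ and differential Galois group $K$.
\item[(ii)] Fix $\ell$. For all sufficiently large $p$ and every nontrivial $\psi$, the sheaf $\cF(X,f)$ is lisse of rank $n$ on $\bA^1$ and pure of weight $m=\dim X$. Its trace function is $(-1)^m\sum_{X(\mathbb F_q)}\psi(f+ty)$, and its geometric monodromy group is $K$.
\end{enumerate}
\end{thm}

\begin{table}[h]
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l|l|l|r|}\hline
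$K$&$X$&$f$&$n$\\\hline
$G_2$&$\{y\ne0\}\subset\bA^2$&$x^2y+y^7$&$7$\\\hline
$F_4$&$\{y\ne0\}\subset\bA^2$&$x^3y-xy^9-\frac5{13}y^{13}$&$26$\\\hline
$E_6$&$\bA^2$&$x^3y-xy^9-\frac5{13}y^{13}+2x+y^4$&$27$\\\hline
$E_7$&$\bA^3$&$x^2z+yz^2-21y^{10}z+37xy^{14}+\frac{2791}{19}y^{19}$&$56$\\\hline
$E_8$&$\{y\ne0\}\subset\bA^4$&$y\,\big(v^2+Q(x,y,z)\big)$&$248$\\\hline
\end{tabular}
\vspace{0.8em}
\caption{Phases $f+ty$ with exceptional monodromy}\label{ta:main}
\end{table}

\begin{rem}
Summing over $x$ in the first row gives Theorem \ref{t:Katz}. Summing over $v$ in the last row gives the three-variable sums $\sum\chi_2(y)\psi(yQ+ty)$. In each row, the normaliser of $K$ in $\mathrm{GL}_n$ is $K\cdot\bGm$. So after a constant twist, Deligne's equidistribution theorem \cite{Del} applies with Sato--Tate group the compact form of $K$.
\end{rem}

\subsection{Applications to rigid connections}
An irreducible connection on an open subset of $\mathbb P^1$ is \emph{linearly rigid} if its formal types determine it among all connections of the same rank. This is much stronger than rigidity as a $G$-connection. Linearly rigid connections are those which the Katz--Arinkin algorithm builds from rank one \cite{BE,Ari}. To our knowledge, $G_2$ is the only exceptional group previously known to be the differential Galois group of such a connection \cite{Katz90,DR,Jak}.

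\begin{thm}\label{t:rigid}
Let $G$ be of type $F_4$, let $E=p_4$ span the highest root space, and let $\check\rho$ be the half-sum of the positive coroots. The generalised Frenkel--Gross connection
\[
\nabla=d+\tfrac1{13}\,(N-\check\rho+\tau E)\,\frac{d\tau}{\tau}
\]
has differential Galois group $F_4$. In the $26$-dimensional representation, it is linearly rigid.
\end{thm}

\subsection{Relation to earlier work}
The polynomials in the rows $F_4$ and $E_7$ are known in physics. Lerche and Warner \cite{LW} found them, in other coordinates, as Landau--Ginzburg potentials of Kazama--Suzuki models, and related their solitons to roots. Eguchi, Warner and Yang \cite{EWY} constructed deformed potentials case by case for the minuscule weights of simply laced groups. See \cite{GH} for the link with Stokes data. These constructions concern the Jacobian algebra, which is the classical limit of Theorem \ref{t:LG}(i). What we add is the identification of the connection itself and its consequences for monodromy. Lam and Templier \cite{LT} proved a mirror theorem for the Frenkel--Gross connection, with potentials in $\dim G/P_\mu$ variables.

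The connection $\Ai_\fg(0)$ is the topological ODE of \cite{BDY}. In types $A$, $D$ and $E_6$, Dubrovin, Yang and Zagier \cite{DYZ} related its solutions to a special point of the Frobenius manifold of the simple singularity. This is close to the case $w'=0$ of Theorem \ref{t:LG}(ii). Simple singularities also occur in the quantum cohomology of coadjoint varieties \cite{PS}. The monodromy of the Airy local systems attached to $G$ is studied by $p$-adic methods in \cite{XY}.

\subsection{Future directions}
We do not give an explicit bound for $p$ in Theorem \ref{t:main}(ii). It would be interesting to find one, and to determine the groups for small $p$. We also do not know whether $E_6$, $E_7$ or $E_8$ is the differential Galois group of a linearly rigid irregular connection.

\subsection{Structure of the paper}
In \S\ref{s:prelim}, we extend the Airy family to a flat connection on the Kostant slice. In \S\ref{s:generating}, we give a criterion for a flat connection to come from a polynomial. Theorem \ref{t:LG} is proved in \S\ref{s:LG}. The two parts of Theorem \ref{t:main} are proved in \S\ref{s:explicit} and \S\ref{s:sums}, and Theorem \ref{t:rigid} in \S\ref{s:rigid}.

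\section{Lie-theoretic preliminaries}\label{s:prelim}

\subsection{Notation}\label{ss:notation}
Let $\ft\subset\fg$ be a Cartan subalgebra, $W$ the Weyl group, and $\langle\,,\rangle$ the Killing form. The exponents $e_i=d_i-1$ satisfy $e_i+e_{r+1-i}=h$. Fix a principal $\mathfrak{sl}_2$-triple $(N,2\check\rho,N^+)$, with $N$ a sum of negative simple root vectors. Let $\fp$ be the centraliser of $N^+$, with a basis $p_1,\dots,p_r$ such that $[\check\rho,p_i]=e_ip_i$. Put $E=p_r$.

By Kostant \cite{Kos59,Kos63}, the slice $N+\fp$ maps isomorphically to $\ft/W$, so $\bC[w]=\bC[\ft]^W$. Each $\Lambda(w)$ is regular and satisfies $\fg=[\Lambda(w),\fg]\oplus\fp$. The element $N+E$ is regular semisimple.

\subsubsection{Gradings}
Let $\hbar$ be a variable of degree $h+1$. In any representation, an eigenvector of $\check\rho$ with eigenvalue $j$ is given degree $-j$. Then $\Lambda$ and $\hbar\p_t$ both have degree $1$.

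We will often use the graded Nakayama lemma in the following form. Consider a homogeneous map between free modules, bounded below, over a positively graded polynomial ring. If it is injective modulo the variables, then it is injective with free cokernel. If it is bijective modulo the variables, then it is bijective.

\subsection{The centraliser of $\Lambda$}
There are unique elements $\zeta_i\in\fg[w]$ which commute with $\Lambda$ and satisfy $\langle\zeta_i,p_k\rangle=\delta_{ik}$. They commute with each other, and $\zeta_i$ has degree $e_i$. Put
\[
\fz=\textstyle\bigoplus_i\bC[w]\zeta_i,\qquad \fI=[\Lambda,\fg[w]]=\fz^\perp,\qquad \fm=\fp^\perp[w].
\]
Then $\fg[w]=\fz\oplus\fm=\fI\oplus\fp[w]$, and $\ad\Lambda:\fm\to\fI$ is bijective. Every $a\in\fg[w]$ is congruent to $\sum_k\langle a,\zeta_k\rangle p_k$ modulo $\fI$.

\begin{lem}\label{l:Gram}
Set $w'=0$. There is a basis $p_1',\dots,p_r'$ of $\fp$ such that, modulo $\fI$,
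\[
\zeta_i\equiv t\,p_i',\qquad \p_t(t^k\zeta_i)\equiv(k+e_i/h)\,t^kp_i'\quad(k\ge0).
\]
\end{lem}

\begin{proof}
The polynomial $\langle\zeta_i,\zeta_k\rangle\in\bC[t]$ is homogeneous, of degree strictly between $0$ and $2h$. It therefore equals $\gamma_{ik}t$ for a constant $\gamma_{ik}$. The matrix $(\gamma_{ik})$ is invertible because $N+E$ is regular semisimple. Put $p_i'=\sum_k\gamma_{ik}p_k$.

Homogeneity gives $ht\,\p_t\zeta_i-[\check\rho,\zeta_i]=e_i\zeta_i$. Since $\langle[\check\rho,\zeta_i],\zeta_k\rangle=\langle\check\rho,[\zeta_i,\zeta_k]\rangle=0$, we get $\p_t\zeta_i\equiv(e_i/h)p_i'$. The lemma follows.
\end{proof}

\subsection{A flat connection on the slice}
Consider the operator $D=\hbar\p_t+\ad\Lambda$ on $\fg[w,\hbar]$. The next proposition says that the Airy family is isomonodromic, with polynomial deformation equations. Its classical limit is a form of Saito's theorem on the primitive vector field \cite{Sai93}.

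\begin{prop}\label{p:flat}
\begin{enumerate}
\item[(i)] The operator $D$ is injective. After setting $\hbar=1$ and giving $w'$ any value, it is bijective on $\fg[t]$.
\item[(ii)] There are unique $B_i\in\fg[w,\hbar]$ with $DB_i=\hbar p_i$. They have degree $h+1-d_i$, and $B_r=\Lambda$. In any representation, the operators $D_i=\hbar\p_{w_i}+B_i$ commute.
\item[(iii)] The elements $b_i=B_i|_{\hbar=0}$ form a basis of $\fz$, and $\p_tb_i\equiv p_i\pmod\fI$.
\end{enumerate}
\end{prop}

\begin{proof}
Define a $\bC[w',\hbar]$-linear map
\[
D':\fz[\hbar]\oplus\fm[\hbar]\to\fg[w,\hbar],\qquad(\zeta,a)\mapsto\p_t\zeta+Da .
\]
It is homogeneous after shifting the gradings of the two summands. Modulo $(w',\hbar)$, it is the map $(\zeta,a)\mapsto\p_t\zeta+[\Lambda,a]$, which is bijective by Lemma \ref{l:Gram}. Hence $D'$ is bijective. Since $D(\zeta+a)=D'(\hbar\zeta,a)$, we obtain (i).

Write $p_i=D'(\zeta,a)$ and put $B_i=\zeta+\hbar a$. Then $DB_i=\hbar p_i$, which says that $D_i$ commutes with $D_r=\hbar\p_t+\Lambda$. The commutator $[D_i,D_j]$ is thus an element of $\fg[w,\hbar]$ killed by $D$, so it vanishes. This proves (ii).

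Setting $\hbar=0$ gives $b_i\in\fz$ and $\p_tb_i\equiv p_i$. By Lemma \ref{l:Gram}, modulo $w'$ the $b_i$ are obtained from the $\zeta_i$ by a constant invertible matrix. Nakayama's lemma gives (iii).
\end{proof}

\section{Generating polynomials}\label{s:generating}
This section gives a graded algebraic version of two standard facts. A smooth Lagrangian has a generating family \cite[\S19]{AGV}, and a line bundle on a contractible Lagrangian has a unique quantisation, cf. \cite{BGKP}.

\subsection{Statement of the criterion}
Let $A$ be either $\bC$ or $\bC[y]$ with $\deg y=1$. Let $R=A[w_1,\dots,w_k]$, where $0<\deg w_i<d$, and let $\lambda$ be a variable of degree $d$.

\begin{defe}
A \emph{$\lambda$-connection} is a graded free $R[\lambda]$-module $M$ of finite rank, with commuting $A[\lambda]$-linear operators $D_i$ of degree $d-\deg w_i$ such that $[D_i,w_j]=\lambda\delta_{ij}$. We write $\tau_i$ for the operator induced by $D_i$ on $M/\lambda M$, and $\cO(M)$ for the $R$-algebra generated by the $\tau_i$.
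\end{defe}

For $\Phi\in R[x_1,\dots,x_c]$ homogeneous of degree $d$, put
\[
\mathcal B(\Phi)=R[x,\lambda]\Big/\sum_j(\lambda\p_{x_j}+\p_{x_j}\Phi)R[x,\lambda],\qquad D_i=\lambda\p_{w_i}+\p_{w_i}\Phi .
\]

\begin{prop}\label{p:generating}
Let $M$ be a $\lambda$-connection. Assume that $\cO=\cO(M)$ is a graded polynomial ring over $A$, and that $M/\lambda M$ is generated over $\cO$ by the image of a homogeneous element $e$. Choose $I\subset\{1,\dots,k\}$ such that the $\tau_i$, $i\in I$, are minimal generators of $\cO/R_+\cO$. Let $J$ be the complement of $I$. Then there is a homogeneous polynomial
\[
\Phi=S(x_I,w_J)+\sum_{i\in I}x_iw_i,\qquad S\in A[x_I,w_J],\quad\deg x_i=d-\deg w_i,
\]
and an isomorphism $M\simeq\mathcal B(\Phi)$ taking $e$ to $1$. It identifies $\cO$ with $R[x]/(\p_x\Phi)$.

Moreover, every $A[\lambda]$-linear endomorphism of $M$ commuting with all $w_i$ and $D_i$ is multiplication by an element of $A[\lambda]$.
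\end{prop}

\subsection{Proof of Proposition \ref{p:generating}}

\subsubsection{Coordinates}
We first show that $\cO=A[\tau_I,w_J]$, with free generators. Reducing modulo $y$, we may assume $A=\bC$. Then $\cO$ is a polynomial ring in $k$ variables, since it is finite and free over $R$.

The ideal $\mathfrak a=\ker(\bC[w,\tau]\to\cO)$ is closed under the Poisson bracket. Indeed, if two operators send $M$ into $\lambda M$, then their commutator sends $M$ into $\lambda^2M$, and $M$ has no $\lambda$-torsion. Hence the linear parts of the elements of $\mathfrak a$ form an isotropic subspace $L$ of the span of the $w_i$ and $\tau_i$. It has dimension $k$.

Let $L'$ be the projection of $L$ to the span of the $\tau_i$. By the choice of $I$, this span is $L'\oplus\mathrm{span}(\tau_I)$. Suppose that $a+b\in L$, with $a\in\mathrm{span}(\tau_I)$ and $b\in\mathrm{span}(w_J)$. Then $a\in L'$, so $a=0$. Now $b$ is orthogonal to both $L'$ and $\tau_I$, so $b=0$. Thus $\tau_I$ and $w_J$ form a basis of the cotangent space of $\cO$ at the origin, which proves the claim.

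\subsubsection{The polynomial}
Let $x_i$ act on $M$ by $D_i$ for $i\in I$. This makes $M$ a module over $A[x_I,w_J,\lambda]$. It has no $\lambda$-torsion and is free on $e$ modulo $\lambda$, so it is free on $e$. By the commutation relations, the remaining operators have the form
\[
w_i=-(\lambda\p_{x_i}+a_i)\quad(i\in I),\qquad D_j=\lambda\p_{w_j}+a_j\quad(j\in J),
\]
with $a_i,a_j\in A[x_I,w_J,\lambda]$.

These operators commute, so the form $\sum a_i\,dx_i+\sum a_j\,dw_j$ is closed. It equals $dS$, where $S$ is homogeneous of degree $d$ and vanishes at $x_I=w_J=0$. As $\deg\lambda=d$, the polynomial $S$ does not involve $\lambda$.

In $\mathcal B(\Phi)$, the relations $\lambda\p_{x_i}+\p_{x_i}S+w_i$ eliminate the variables $w_I$. What remains is $A[x_I,w_J,\lambda]$ with exactly the operators above. This gives the isomorphism.

Finally, an endomorphism commuting with $x_I$ and $w_J$ is multiplication by a polynomial. If it also commutes with $w_I$ and $D_J$, then this polynomial lies in $A[\lambda]$. \qed

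\subsection{Uniqueness}
The following is the usual Mather--Yau argument.

\begin{lem}\label{l:Mather}
Let $f,g\in A[x_1,\dots,x_c]$ be homogeneous of degree $d$, where the $x_j$ have positive degrees. Assume that $(\p_xf)=(\p_xg)$, and that this ideal $\mathfrak j$ contains $f-g$. Then a graded $A$-algebra automorphism takes $f$ to $g$.
\end{lem}

\begin{proof}
Put $f_s=(1-s)f+sg$. We have $(\p_xf_s)\subseteq\mathfrak j$, with equality on a Zariski open subset of $\bC$ containing $0$ and $1$. For $s$ in this subset, the tangent space at $f_s$ to its orbit under graded automorphisms is $\mathfrak j_d$. This space is independent of $s$ and contains $\p_sf_s$. By \cite[Lemma 3.1]{Mat}, these $f_s$ lie in one orbit.
\end{proof}

\section{Proof of Theorem \ref{t:LG}}\label{s:LG}

\subsection{Minuscule representations}\label{ss:minuscule}
By Proposition \ref{p:flat}, $M=V[w,\hbar]$ is a $\lambda$-connection, with $A=\bC$ and $\lambda=\hbar$. The operator $\tau_i$ is the action of $b_i$ on $V[w]$.

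We use the following theorem \cite{Gin}, see also \cite{Pan}: \emph{a minuscule representation is generated by its highest weight vector under the centraliser of $N$.} (Under geometric Satake, this says that the cohomology of the affine Grassmannian surjects onto that of a minuscule Schubert variety.) The $b_i(0)$ span this centraliser. By Nakayama's lemma, $V[w]$ is cyclic over $\cO=\cO(M)$.

The eigenvalues of $\Lambda$ on $V$ are the weights, viewed as functions on $\ft$. They are distinct and form one $W$-orbit. So the commutant of $\Lambda$ over $\bC(w)$ is the field $\bC(w)[\Lambda]\simeq\bC(\ft)^{W_\mu}$, where $W_\mu$ is the stabiliser of $\mu$. The ring $\cO$ lies in this field and is integral over $\bC[w]$. We thus have a graded inclusion $\cO\subseteq\bC[\ft]^{W_\mu}$.

Since $\mu$ is minuscule, the height of $\mu-\sigma\mu$ is the minimal length in the coset $\sigma W_\mu$. Hence $V[w]$ and $\bC[\ft]^{W_\mu}$ have the same Hilbert series, up to a shift, and
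\[
\cO=\bC[\ft]^{W_\mu}.
\]
This is a polynomial ring, and $\cO/(w)=H^*(G/P_\mu,\bC)$ by Borel's theorem.

Now apply Proposition \ref{p:generating}. The only $\tau_i$ of degree one is $\tau_r$, so $r\in I$. Writing $y=x_r$, we see that the generating polynomial has the form $\Phi(x,y;w')+ty$. Setting $\hbar=1$ and specialising $w'$ proves (i).

\subsection{The adjoint representation}\label{ss:adjoint}
Now let $G$ be simply laced, and put $M=\fg[w,\hbar]$. The module $M/\hbar M$ is no longer cyclic in general. We will replace $M$ by a lattice in its Fourier transform.

\subsubsection{The lattice}
Let $y$ act on $M$ by $D=D_r$. Then $M$ is a $\bC[y,w',\hbar]$-module without $y$-torsion. The operators $D_i$ and $t$ extend to $M[y^{-1}]$, and $[y,t]=\hbar$. Put $\lambda=\hbar/y$, which has degree $h$. Let $\cH\subset M[y^{-1}]$ be the $\bC[y,w',\lambda]$-submodule generated by $\fg[w]$.

Since $[t,y]=-y\lambda$ and $[t,\lambda]=\lambda^2$, the operator $t$ preserves $\cH$. For $a\in\fg[w]$, the equation $Da=ya$ reads
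\begin{equation}\label{eq:basic}
[\Lambda,a]=y\,(a-\lambda\p_ta)\qquad\text{in }\cH.
\end{equation}
In particular, $\fI\subset y\cH$.

\begin{lem}\label{l:free}
The module $\cH$ is free over $\bC[y,w',\lambda]$, with basis $p_1,\dots,p_r$.
\end{lem}

\begin{proof}
In this proof, treat $y$ as an indeterminate and put $\hbar=y\lambda$. Then $M[y^{-1}]$ is the cokernel of $D-y$ on $\fg[w,y^{\pm1},\lambda]$. On $\fz$, we have $D-y=y(\lambda\p_t-1)$. So $M[y^{-1}]$ is also obtained by inverting $y$ in the cokernel of
\[
\delta:\fz[y,\lambda]\oplus\fm[y,\lambda]\to\fg[w,y,\lambda],\qquad(\zeta,a)\mapsto(\lambda\p_t-1)\zeta+(D-y)a .
\]
Modulo $(y,w',\lambda)$, this map is $(\zeta,a)\mapsto-\zeta+[\Lambda,a]$. By Lemma \ref{l:Gram}, it is injective with cokernel $\fp$. Hence $\operatorname{coker}\delta$ is free on the $p_i$. Having no $y$-torsion, it equals $\cH$.
\end{proof}

\subsubsection{The connection}
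Let $i<r$ and $a\in\fg[w]$. Since $\fz$ is abelian, $[b_i,a]$ lies in $\fz^\perp=\fI$. Write $[b_i,a]=[\Lambda,a']$. As $D_ia\equiv[b_i,a]$ modulo $\hbar M$, equation \eqref{eq:basic} gives
\[
y^{-1}D_i\,a\in a'+\lambda\cH .
\]
So the operators $y^{-1}D_i$ make $\cH$ a $\lambda$-connection over $R=\bC[y][w']$, with $d=h$.

Differentiating $[\Lambda,b_i]=0$ gives $[b_i,E]=[\Lambda,\p_tb_i]$. By Proposition \ref{p:flat}(iii), it follows that $\tau_iE\equiv p_i$ modulo $y$. Hence $E$ generates $\cH/\lambda\cH$ over $\cO=\cO(\cH)$. By Lemma \ref{l:free}, the Hilbert series of $\cO$ is
\begin{equation}\label{eq:Hilbert}
\frac{\sum_iq^{e_i-1}}{(1-q)\prod_{i<r}(1-q^{d_i})}.
\end{equation}

\begin{lem}\label{l:ring}
Let $\theta$ be the highest root. Then $\cO=\bC[\ft]^{W_\theta}$, with $y$ corresponding to $\theta$, and with $w_i$ and $t$ corresponding to the basic invariants. In particular, $\cO$ is a polynomial ring over $\bC[y]$.
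\end{lem}

\begin{proof}
Put $k=\bC(y,w')$. Then $(\cH/\lambda\cH)\otimes k$ is the cokernel of $\ad\Lambda-y$ on $\fg\otimes k[t]$. The operators $\tau_i=y^{-1}\ad b_i$ are $k[t]$-linear.

The determinant of $\ad\Lambda-y$ is $\pm y^r\Delta$, where $\Delta=\prod_\alpha(y-\alpha)$. Since $W$ is transitive on the roots, $\Delta$ is irreducible in $\bC[w,y]$. So the cokernel is one-dimensional over the field $k[t]/(\Delta)\simeq\bC(\ft)^{W_\theta}$. As in \S\ref{ss:minuscule}, integrality gives a graded inclusion $\cO\subseteq\bC[\ft]^{W_\theta}$.

It remains to compare Hilbert series. If $\sigma\theta$ has height $j>0$ (resp. $-j<0$), then the minimal length in $\sigma W_\theta$ is $h-1-j$ (resp. $h-2+j$). The number of roots of height $j>0$ is $\#\{i\mid e_i\ge j\}$. The length generating function of $W/W_\theta$ is therefore
\[
\sum_i\frac{q^{h-1-e_i}-q^{h-1+e_i}}{1-q}=\frac{1-q^h}{1-q}\sum_iq^{e_i-1}.
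\]
Dividing by $\prod_{i\le r}(1-q^{d_i})$ gives \eqref{eq:Hilbert}.
\end{proof}

\subsubsection{The polynomial}
Proposition \ref{p:generating} now gives a polynomial $F(x;y,w')$ of degree $h$ and an isomorphism $\cH\simeq\mathcal B(F)$ taking $E$ to $1$. Let $c$ be the number of variables $x_j$, and let $q_j$ be their degrees.

The Jacobian algebra of $F_0=F(x;0,0)$ has Hilbert series $\sum q^{e_i-1}$. Its top degree is that of the Hessian, so
\begin{equation}\label{eq:Hessian}
ch-2\textstyle\sum_jq_j=h-2 .
\end{equation}
As this degree is less than $h$, the singularity $F_0$ is simple \cite{Sai74}. Its exponents show that it has the same type as $G$.

\subsubsection{The operator $t$}
Put $\kappa=(c-1)/2$, and consider the operator
\[
T=-\big(\hbar\p_y+\p_y(yF)+\kappa\lambda\big)
\]
on $\mathcal B(F)[y^{-1}]$, where $\p_y$ is taken with $\hbar$ fixed. It preserves $\mathcal B(F)$. It has the same commutators as $t$ with $y$, $\hbar$, $w_i$ and $D_i$ for $i<r$. By the last part of Proposition \ref{p:generating}, we have $t-T=\alpha y^h+\beta\lambda$ for some constants $\alpha$ and $\beta$. After adding a multiple of $y^h$ to $F$, we may assume $\alpha=0$.

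To find $\beta$, we apply both operators to $E$ and work modulo $(y,w')$. Taking $a=\Lambda$ and $a=\check\rho$ in \eqref{eq:basic} gives $\Lambda=\lambda E$ and $[\Lambda,\check\rho]=y\check\rho$. Subtracting, we get
\[
\textstyle\sum_id_iw_ip_i=\lambda E-y\check\rho .
\]
Hence $tE\equiv(\lambda/h)E$. In $\mathcal B(F)$, the element $\sum_jq_j(\lambda\p_{x_j}+\p_{x_j}F)x_j$ is zero, so $hF_0\equiv-\lambda\sum q_j$. By \eqref{eq:Hessian},
\[
T\cdot1\equiv\lambda\Big(\frac{\sum q_j}{h}-\kappa\Big)=\frac\lambda h .
\]
Thus $\beta=0$ and $t=T$.

Finally, set $\hbar=1$ and specialise $w'$. By Proposition \ref{p:flat}(i), the module $M[y^{-1}]$ becomes $\Ai_\fg(w')$. The module $\mathcal B(F)[y^{-1}]$, with $t$ acting by $T$ and $\p_t$ by $y$, becomes the twisted Gauss--Manin connection of $y^\kappa e^{y(F+t)}$. This proves (ii). \qed

\section{Exceptional differential Galois groups}\label{s:explicit}
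In this section, we prove Theorem \ref{t:main}(i). We identify connections up to a rescaling of $t$, which does not change the differential Galois group.

\subsection{Two reductions}
The first is the theorem of Kamgarpour and Sage \cite[Theorem 5 and \S7.2]{KS}, of which we need the following cases. The differential Galois group of $\Ai(w')$ is $G$ in types $E_7$ and $E_8$. In type $E_6$, it is $E_6$ or $F_4$. For $w'=0$, it is $F_4$ in type $E_6$ and $G_2$ in type $D_4$.

The second concerns a minuscule representation $V$. Let $g$ be a weighted homogeneous polynomial of degree $h+1$ whose Jacobian algebra is $H^*(G/P_\mu,\bC)$, and whose variables are minimal generators. An isomorphism between the Jacobian algebras of $g$ and $\Phi(\,\cdot\,;0)$ lifts to the polynomial rings. By Lemma \ref{l:Mather}, a graded change of variables takes $\Phi(\,\cdot\,;0)$ to $g$. It rescales the unique variable of degree one. Therefore
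\begin{equation}\label{eq:recognise}
\GM(\bA^c,g)\simeq\Ai_V(0).
\end{equation}

\subsection{Types $G_2$ and $F_4$}\label{ss:F4}
The Jacobian algebra of $x^2y+y^7$, with $\deg x=3$, is the cohomology of the six-dimensional quadric. So \eqref{eq:recognise} applies to the vector representation of $D_4$.

By \cite[\S2.3]{CMP}, the cohomology of the Cayley plane $E_6/P_1$ has generators $a,b$ of degrees $1,4$ and relations
\[
R_9=3ab^2-6a^5b+2a^9,\qquad R_{12}=b^3-12a^8b+5a^{12}.
\]
Put $a=y$, $b=x+y^4$ and $g=x^3y-xy^9-\frac5{13}y^{13}$. Then $\p_xg=R_9$ and $\p_yg=R_{12}-y^3R_9$. So \eqref{eq:recognise} applies to the $27$-dimensional representation of $E_6$.

In both cases, denote the polynomial by $g$. The connection $\GM(\bA^2,g)$ is the direct sum of the trivial connection and an irreducible one, with group $G_2$ or $F_4$. Eliminating $t$, we can write it as
\[
\bC[x,y]/(\p_x+\p_xg)\bC[x,y],
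\]
with $\p_t$ acting by $y$. Since $y$ divides $\p_xg$, the operator $y$ is surjective. It is injective on the irreducible summand and locally nilpotent on the trivial one. Restricting to $y\ne0$ inverts $y$, and so leaves exactly the irreducible summand. This proves the first two rows.

\subsection{Type $E_6$}
We keep the polynomial $g=x^3y-xy^9-\frac5{13}y^{13}$. For $t\neq0$, the critical points of $g+ty$ are the three points with $y=0$ and $x^3=-t$, together with the $24$ points satisfying
\begin{equation}\label{eq:critical}
y^4=\epsilon\sqrt3\,x,\qquad t=(2+\epsilon\sqrt3)^3x^3,\qquad\epsilon=\pm1 .
\end{equation}
At these $24$ points, $y$ takes distinct nonzero values.

Let $s$ be the coordinate of degree $9$ on the slice, and set the other components of $w'$ to zero. The set $I$ of Proposition \ref{p:generating} consists of the indices of $s$ and $t$. After a change of variables, the generating polynomial is therefore $g+s\xi+ty$, for some nonzero $\xi$ of degree $4$.

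\begin{lem}
The polynomial $\xi$ is a multiple of $2x+y^4$.
\end{lem}

\begin{proof}
Set $s=0$ and fix $t\ne0$. Let $b$ be the element $b_i$ of degree $4$. The critical points correspond to the weights $\nu$ of $V$ with respect to the centraliser of $\Lambda$. Up to a constant, $y$ and $\xi$ take the values $\nu(\Lambda)$ and $\nu(b)$ at these points.

The element $\check\rho(e^{2\pi i/12})$ acts on this centraliser as a Coxeter element \cite{Kos59}. Its eigenvalues are the primitive twelfth and cube roots of unity. By homogeneity, $\Lambda$ and $b$ are eigenvectors, with eigenvalues of orders $12$ and $3$.

Let $\nu_1,\nu_2,\nu_3$ be the weights which kill $\Lambda$. Being rational, they kill the Galois conjugates of its eigenline. So they lie in the plane $\Pi$ on which the Coxeter element has order $3$. They form an orbit with sum zero, and $\nu_i(b)^3$ is independent of $i$.

Normalise the roots to have square length $2$. Then two distinct weights of $V$ have inner product $\frac13$ or $-\frac23$. The inner products of any other weight $\nu$ with the $\nu_i$ are thus $\frac13,\frac13,-\frac23$ in some order. This means that $\nu$ projects to $-\nu_i/2$ in $\Pi$ for some $i$. Hence $\nu(b)^3=-\nu_1(b)^3/8$.

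Write $\xi=\alpha x+\beta y^4$. By \eqref{eq:critical}, the last equation becomes
\[
(\alpha+\epsilon\sqrt3\,\beta)^3=\alpha^3(2+\epsilon\sqrt3)^3/8\qquad(\epsilon=\pm1).
\]
In particular $\alpha\ne0$, and we may take $\alpha=2$. Then $2\pm\sqrt3\,\beta=\omega_\pm(2\pm\sqrt3)$ with $\omega_\pm^3=1$. Adding these equations and using the triangle inequality gives $\omega_\pm=1$. So $\beta=1$.
\end{proof}

It follows that, for every $s$, the polynomial $g+s(2x+y^4)$ defines an Airy connection. If its group were $F_4$, it would have a nonzero flat section. Thus $y$ would not be injective on
\[
\bC[x,y]/(\p_x+3x^2y-y^9+2s)\bC[x,y].
\]
But for $s\ne0$, the operator $\p_x+2s$ is injective on $\bC[x]$, which implies that $y$ is injective. So the group is $E_6$ for every $s\ne0$.

\subsection{Type $E_7$}
By \cite[\S2.3]{CMP}, the cohomology of $E_7/P_7$ has generators $a,b,c$ of degrees $1,5,9$ and relations
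\begin{gather*}
R_{10}=b^2-10a^5b+2ac+4a^{10},\qquad R_{14}=2bc-12a^9b+2a^5c+5a^{14},\\
R_{18}=c^2+922a^{13}b-198a^9c-385a^{18}.
\end{gather*}
The polynomial
\[
U=ac^2+c\,(b^2-10a^5b+4a^{10})-2a^4b^3+24a^9b^2-19a^{14}b+\tfrac{74}{19}a^{19}
\]
satisfies
\[
\p_cU=R_{10},\quad\p_bU=R_{14}-6a^4R_{10},\quad\p_aU=R_{18}-17a^4R_{14}+(136a^8-8a^3b)R_{10}.
\]
So \eqref{eq:recognise} applies to $U$ and the $56$-dimensional representation. The substitution $a=y$, $b=x+3y^5$, $c=z+2xy^4-2y^9$ turns $U$ into the polynomial of Table \ref{ta:main}.

\subsection{Type $E_8$}
By Nakagawa \cite[\S\S2--3]{Nak}, the rational cohomology of $E_8/P_8$ has generators $a,b,c$ of degrees $1,6,10$. It has homogeneous relations of degrees $20,24,30$, which for $a=1$ read
\begin{align*}
R_{20}&=9+45b+12c+60b^2+30bc+10b^3+3c^2,\\
R_{24}&=11+60b+21c+105b^2+60bc+60b^3+9c^2+30b^2c+5b^4,\\
R_{30}&=-9-24b-12c+36bc-40b^3-12c^2+120b^2c-140b^4+24bc^2-40b^3c-16b^5-8c^3.
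\end{align*}
Let $U$ be the homogeneous polynomial of degree $30$ which for $a=1$ reads
\[
U=c^3+(6+15b)c^2+(9+45b+60b^2+10b^3)c+b^5+20b^4+75b^3+75b^2+29b+\tfrac{483}{124}.
\]
Still with $a=1$, we have
\[
\p_cU=R_{20},\quad\p_bU=R_{24}+2R_{20},\quad\tfrac14R_{30}=31U-(4+8b+11c)\p_cU-(3+7b)\p_bU .
\]
The substitution $a=y$, $b=z$, $c=x-5y^4z-2y^{10}$ turns $U$ into $Q$. Hence
\[
H^*(E_8/P_8,\bC)\simeq\bC[x,y,z]/(\p_xQ,\p_zQ,Q).
\]

Now let $F$ be the polynomial of \S\ref{ss:adjoint}, restricted to $w'=0$. Its variables $x_1,x_2$ have degrees $10$ and $6$. Modulo $\lambda$ and the $\p_{x_j}F$, the operator $t$ acts by $-\p_y(yF)\equiv-31F$. By Lemma \ref{l:ring} and Borel's theorem,
\[
H^*(E_8/P_8,\bC)\simeq\bC[x_1,x_2,y]/(\p_{x_1}F,\p_{x_2}F,F).
\]

Lift the resulting isomorphism to the two polynomial rings. It rescales $y$ and identifies the two ideals. Comparing degrees below $30$, it identifies $(\p_{x_1}F,\p_{x_2}F)$ with $(\p_xQ,\p_zQ)$. Modulo this smaller ideal, $F$ is a nonzero multiple of $Q$. By Lemma \ref{l:Mather} and a weighted rescaling, a graded change of variables takes $yF$ to $yQ$.

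Thus $\Ai_\fg(0)$ is the twisted Gauss--Manin connection of $y^{1/2}e^{yQ+ty}$. Integrating $e^{yv^2}$ over $v$ produces the factor $y^{-1/2}$, which defines the same connection as $y^{1/2}$. This proves the last row, and hence Theorem \ref{t:main}(i). \qed

\section{Exponential sums}\label{s:sums}
In this section, we prove Theorem \ref{t:main}(ii). As in \cite[Chapter 14]{Katz90}, the method is to compare with characteristic zero. Fix a row $(K,X,f,n)$ of the table. We write $H^i_{\rm dR}(X,\varphi)$ for the cohomology of $d+d\varphi\wedge$.

\subsection{Two facts in characteristic zero}
For $y\ne0$, the polynomial $f$ in the remaining variables is a lower order deformation of a weighted homogeneous isolated singularity. Its leading part is a multiple of $x^2$, $x^3$, $x^3$, $x^2z+yz^2$ or $v^2+x^3+z^5$, according to the row.

\begin{lem}\label{l:zero}
\begin{enumerate}
\item[(i)] For every $t_0\in\bC$, the space $H^i_{\rm dR}(X,f+t_0y)$ has dimension $n$ if $i=m$, and is zero otherwise.
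\item[(ii)] For all but finitely many $t_0$, the map from compactly supported to ordinary twisted cohomology is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Consider the twisted de Rham complex in the variables other than $y$. It has cohomology only in the top degree, since the leading terms of the partial derivatives form a regular sequence. This cohomology is $\GM(X,f)$, and the remaining differential is $t_0-t$. As $\GM(X,f)$ is free of rank $n$ over $\bC[t]$, the claim follows.

(ii) Let $\mathcal N_!$ and $\mathcal N_*$ be the two direct images of $e^f$ under $y:X\to\bA^1$. The Fourier transform of $\mathcal N_*$ is $\GM(X,f)$, so $\mathcal N_*$ is irreducible. The same holds for $-f$, by a weighted rescaling. (In type $E_6$, this changes the nonzero parameter $s$.) By duality, $\mathcal N_!$ is irreducible.

The restriction of $f$ to a general fibre of $y$ is a tame polynomial, by the description above. For such polynomials, forgetting supports is an isomorphism on twisted cohomology \cite[\S8]{Sab}. So the map $\mathcal N_!\to\mathcal N_*$ is nonzero, and hence is an isomorphism. Apply the Fourier transform and take a general fibre.
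\end{proof}

\subsection{The comparison lemma}
The following is standard, cf. \cite{KL} and \cite[Chapter 14]{Katz90}.

\begin{lem}\label{l:compare}
Let $T$ be a scheme of finite type over $\mathbb Z[1/\ell]$, and let $\cK\in D^b_c(\bA^1_T,\Ql)$. For a geometric point $s$ of $T$, let $n_i(s)$ be the total dimension of the vanishing cycles of ${}^p\cH^i(\cK_s)$ on $\bA^1$. After inverting finitely many primes, the functions $n_i$ are constructible on $T$. Moreover, if $s$ has positive characteristic, then
\[
H^i_c(\bA^1,\cK_s\otimes\cL_\psi)=H^i(\bA^1,\cK_s\otimes\cL_\psi)
\]
has dimension $n_i(s)$.
\end{lem}

\begin{proof}
By noetherian induction, it suffices to work on a dense open subset of an integral $T$ whose generic point has characteristic zero. After shrinking $T$, we may assume that $\cK$ is lisse on a finite \'etale divisor and on its complement, and that its perverse cohomology commutes with passage to fibres. By Abhyankar's lemma, all fibres are tame, and the $n_i$ are constant.

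Let $\mathcal P$ be a tame perverse sheaf on $\bA^1$. Then $\mathcal P\otimes\cL_\psi$ is totally wild at infinity, so its cohomology agrees with and without supports. By Artin vanishing, this cohomology lies in degree zero. The Grothendieck--Ogg--Shafarevich formula shows that its dimension is the total dimension of the vanishing cycles of $\mathcal P$.
\end{proof}

The same dimension formula holds for a regular holonomic $\mathcal D$-module on $\bA^1$ twisted by the exponential. Consequently, if $\varphi$ is a function on a smooth complex variety $Y$ and $\cK_s=R\varphi_!\Ql$, then
\[
n_i(s)=\dim H^{2\dim Y-i}_{\rm dR}(Y,\varphi).
\]
The same is true for isotypic components under a symmetric group which preserves $\varphi$.

\subsection{Proof of Theorem \ref{t:main}(ii)}
Write $\cF=\cF(X,f)$. We will discard finitely many primes finitely many times.

\subsubsection{The sheaf is lisse}
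Apply Lemma \ref{l:compare}, with $T$ the $t$-line and $\cK=R(f+ty)_!\Ql$. By Lemma \ref{l:zero}(i), for large $p$ and every $t\in\overline{\mathbb F}_p$, the space $H^i_c(X,\cL_\psi(f+ty))$ has dimension $n$ if $i=m$ and vanishes otherwise. This gives the trace function, and shows that $\cF$ has constant rank. Since $\mathrm{pr}$ is affine, $\cF$ has no punctual sections. Hence $\cF$ is lisse.

\subsubsection{The sheaf is pure}
Choose an integer $t_0$ as in Lemma \ref{l:zero}(ii), and put $\varphi=f+t_0y$. Apply Lemma \ref{l:compare} to $R\varphi_*\Ql$ and to the cone of $R\varphi_!\Ql\to R\varphi_*\Ql$. For large $p$, their formation commutes with base change. For the cone, all $n_i$ vanish. Thus forgetting supports is an isomorphism on $H^m_c(X,\cL_\psi(\varphi))$, and the stalk $\cF_{t_0}$ is pure of weight $m$.

A lisse mixed sheaf has a filtration with pure lisse quotients. So $\cF$ is pure, and therefore geometrically semisimple \cite[\S3.4]{Del}. Let $\Gamma\subseteq\mathrm{GL}_n$ be its geometric monodromy group.

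\subsubsection{Tensor invariants}
Fix $k\ge1$. Apply Lemma \ref{l:compare} to the isotypic components for the $S_k$-invariant function
\[
f_1+\dots+f_k+t(y_1+\dots+y_k)\qquad\text{on }X^k\times\bA^1 .
\]
By the K\"unneth formula, the $\ell$-adic cohomology with compact supports in degree $km+2$ is $H^2_c(\bA^1,\cF^{\otimes k})$. The de Rham cohomology in the complementary degree $km$ is the space of flat sections of $\GM(X,f)^{\otimes k}$. On both sides, $S_k$ acts by permutations, twisted by the $m$th power of the sign.

Both $\Gamma$ and $K$ are reductive. By Theorem \ref{t:main}(i), for each fixed Schur functor $\mathbb S$ and all large $p$ we get
\begin{equation}\label{eq:moments}
\dim\mathbb S(\Ql^{\,n})^\Gamma=\dim\mathbb S(\bC^n)^K .
\end{equation}
The partition $(1^n)$ shows that $\Gamma\subseteq\mathrm{SL}_n$. The partition $(2,1^{n-2})$ then shows that $\Gamma$ is irreducible.

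\subsubsection{Connectedness}
The group $\pi_0(\Gamma)$ is a quotient of $\pi_1(\bA^1_{\overline{\mathbb F}_p})$, so it is generated by elements of $p$-power order. It is also a quotient of a finite subgroup of $\Gamma$. By Jordan's theorem, it has an abelian normal subgroup of index bounded in terms of $n$. For large $p$, it is therefore an abelian $p$-group.

Assume also that $p>n$. By Clifford theory, the number of irreducible constituents under $\Gamma^\circ$ is a power of $p$, so it equals $1$. Thus $\Gamma^\circ$ is irreducible and semisimple. Its Dynkin diagram has fewer than $p$ vertices, so $\Gamma$ acts on it by inner automorphisms. By Schur's lemma, $\Gamma\subseteq\mu_n\Gamma^\circ$. Hence $\pi_0(\Gamma)$ is trivial.

\subsubsection{Conclusion}
Identify $\Ql$ with $\bC$. The group $\mathrm{SL}_n$ has finitely many conjugacy classes of connected semisimple irreducible subgroups. By a theorem of Larsen and Pink \cite[Theorem 2]{LP}, such a subgroup is determined up to conjugacy by the dimensions of its invariants in all Schur functors. So finitely many Schur functors distinguish $K$ from the other classes. By \eqref{eq:moments}, $\Gamma$ is conjugate to $K$ for all large $p$. \qed

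\section{Application to rigid connections}\label{s:rigid}
We now prove Theorem \ref{t:rigid}. Let $\mathcal V$ be the connection of rank $26$ attached to $\nabla$.

\subsection{The differential Galois group}
A gauge transformation by $\check\rho(t)$ turns $\Ai(0)$ into
\[
d+(N-\check\rho+t^{13}E)\,\frac{dt}{t}.
\]
This is the pullback of $\nabla$ along $\tau=t^{13}$. Since $\Ai(0)$ has differential Galois group $F_4$, so does $\nabla$. In particular, $\mathcal V$ is irreducible.

\subsection{The index of rigidity}
For $s\in\{0,\infty\}$, let $h_s$ be the dimension of the space of endomorphisms of the formal connection $\mathcal V_s$. The singularity at $0$ is regular, so the index of rigidity is
\[
\operatorname{rig}(\mathcal V)=h_0+h_\infty-\operatorname{Irr}_\infty(\operatorname{End}\mathcal V).
\]
It is at most $2$, with equality if and only if $\mathcal V$ is linearly rigid \cite{BE,Ari}.

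The pullback of $\nabla$ extends over $t=0$, so the monodromy at $0$ has order dividing $13$. By the Cauchy--Schwarz inequality, $h_0\ge26^2/13=52$.

At infinity, apply the gauge transformation $\check\rho(\tau^{1/12})^{-1}$. The matrix of $\nabla$ becomes $\frac1{13}(N+E)\tau^{1/12}$ plus a constant. The exponential factors of $\mathcal V$ are therefore the eigenvalues of $N+E$, multiplied by a fixed multiple of $\tau^{1/12}$. By \S\ref{ss:F4} and \eqref{eq:critical}, these eigenvalues are $24$ distinct nonzero numbers, together with $0$ twice. It follows that
\[
\operatorname{Irr}_\infty(\operatorname{End}\mathcal V)=\frac{26^2-24-4}{12}=54 .
\]
It also follows that $\mathcal V_\infty$ is the direct sum of two connections of rank $12$ and a regular singular connection of rank $2$. The last summand has at least two independent endomorphisms, so $h_\infty\ge4$.

We conclude that $\operatorname{rig}(\mathcal V)\ge52+4-54=2$. Hence $\mathcal V$ is linearly rigid. \qed

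\end{document}
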